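# Relative braces and Keller's conjecture on singular Hochschild cochains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keller conjectured in 2018 that his canonical map from the singular Hochschild cohomology of an algebra to the Hochschild cohomology of its dg singularity category lifts to the homotopy category of $B_\infty$-algebras. This was known for split finite-dimensional algebras. We prove the conjecture for all algebras, by an explicit zigzag of strict morphisms of $E_2$-algebras. We extend it to proper dg algebras and to schemes, and we show that the left and right singular Hochschild complexes are always equivalent. The proof constructs a Swiss-cheese action on the singularity category, given by the relative braces of Hoefel, Livernet and Quesney.

## 1. Introduction

Deligne's conjecture, now a theorem, says that the Hochschild complex $C(\mathcal A)$ of a dg algebra or dg category is an $E_2$-algebra. Its relative, or Swiss-cheese, form says that the Hochschild complex of an algebra is the universal $E_2$-algebra acting on it [Ko, DTT, T]. Hoefel, Livernet and Quesney [HLQ] found a small model for such actions, the operad of relative braces. We use relative braces to settle an open comparison problem between two solutions of Deligne's conjecture.

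### The problem

Let $k$ be a commutative ring of finite global dimension, and let $A$ be a $k$-algebra that is projective over $k$. Modules are right modules. Put $\mathbf D^{pc}(A)=\mathbf K^{-,b}(\operatorname{proj}A)$; this is $\mathbf D^b(\operatorname{mod}A)$ when $A$ is right noetherian. The *dg singularity category* $\mathrm{Sg}(A)$ is the dg quotient of $\mathbf D^{pc}_{dg}(A)$ by the perfect complexes.

Let $\bar A=A/k$, and let $\bar C$ denote normalized Hochschild cochains. Wang [W] introduced the *singular Hochschild complex*
$$C_{sg}(A)=\operatorname{colim}_p\ \bar C\big(A,\ A\otimes(s\bar A)^{\otimes p}\big),$$
with transition maps $f\mapsto f\otimes 1$. It computes the Tate–Hochschild cohomology $HH^*_{sg}(A)$. Wang proved Deligne's conjecture for it by constructing a cup product and braces. He works over a field, but his formulas make sense over $k$ and for dg algebras (see [RW] for the latter).

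Keller [K18] constructed a canonical morphism of graded algebras
$$\Phi:HH^*_{sg}(A)\longrightarrow HH^*(\mathrm{Sg}(A)).$$
He proved that $\Phi$ is invertible if $\mathbf D^{pc}_{dg}(A)$ is smooth. It is not invertible in general, as finite inseparable field extensions show.

**Keller's conjecture** [K18]. *The map $\Phi$ lifts to a morphism $C_{sg}(A)\to C(\mathrm{Sg}(A))$ in the homotopy category of $B_\infty$-algebras.*

### Previous results

Chen, Li and Wang [CLW] proved that the two $B_\infty$-algebras are equivalent for radical square zero quiver algebras. They also treated algebras obtained from these by one-point (co)extensions and singular equivalences with level, which include the gentle algebras.

The best previous result is due to Xi and Zhang [XZ]. They proved the conjecture, including the compatibility with $\Phi$, for all split finite-dimensional algebras over a field.

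Both proofs use finite quivers and Leavitt path algebras. They do not apply, for example, to the coordinate ring of a singular variety of positive dimension.

### Results

We call a $B_\infty$-algebra a *Br-algebra* if its bialgebra product is given by braces (see §2). Br-algebras are the algebras over the minimal operad of Kontsevich and Soibelman. This operad is the closed part of the operad of relative braces, and it is an $E_2$-operad over $\mathbb Z$ [KS, HLQ].

Let $\mathrm{Ho}(\mathrm{Br})$ be the localization, at the quasi-isomorphisms, of the category of Br-algebras and strict morphisms. A morphism in $\mathrm{Ho}(\mathrm{Br})$ gives a morphism in the homotopy categories of both $B_\infty$-algebras and $E_2$-algebras.

**Theorem A.** *Keller's conjecture holds. For every $k$ and $A$ as above there is a morphism*
$$\kappa:C_{sg}(A)\longrightarrow C(\mathrm{Sg}(A))$$
*in $\mathrm{Ho}(\mathrm{Br})$ that induces $\Phi$. It is an isomorphism if $\mathbf D^{pc}_{dg}(A)$ is smooth.*

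By [ELS, Theorems A and B], smoothness holds in two large classes:

- finite-dimensional algebras over a field with $A/\operatorname{rad}A$ separable;
- algebras over a perfect field that are finite over a finitely generated centre, in particular all commutative algebras of finite type.

**Theorem B.** *Let $k$ be a field.*

1. *Let $A$ be a dg algebra with $\dim H^*A<\infty$. Let $\mathcal T\supset\operatorname{per}A$ be a full triangulated subcategory of $\mathbf D(A)$ whose objects have finite-dimensional total cohomology. There is a morphism $C_{sg}(A)\to C(\mathcal T_{dg}/\operatorname{per}_{dg}A)$ in $\mathrm{Ho}(\mathrm{Br})$, and it is invertible if $\mathcal T_{dg}$ is smooth.*
2. *Let $k$ be perfect, let $\mathfrak X$ be a separated $k$-scheme of finite type, and let $A$ be the dg endomorphism algebra of a perfect generator of $\mathbf D_{qc}(\mathfrak X)$. Then $C_{sg}(A)$ is isomorphic in $\mathrm{Ho}(\mathrm{Br})$ to the Hochschild complex of the dg singularity category of $\mathfrak X$.*

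In [CLW], $C_{sg}(A)$ is called the *left* singular complex. Its mirror image, with coefficients $(s\bar A)^{\otimes p}\otimes A$, is the *right* singular complex $C^R_{sg}(A)$. The two were known to give the same Gerstenhaber algebra [CLW].

**Theorem C.** *For every $A$ as in Theorem A, and for every dg algebra over a field, $C_{sg}(A)\cong C_{sg}^R(A)$ in $\mathrm{Ho}(\mathrm{Br})$.*

Theorem A shows that $\Phi$ always preserves the Gerstenhaber bracket. In the smooth case it identifies Wang's dg Lie algebra $sC_{sg}(A)$, up to quasi-isomorphism, with the Hochschild dg Lie algebra of $\mathrm{Sg}(A)$. This is the link with deformations of the singularity category expected in [W]. By [K03], the $B_\infty$-type of $C_{sg}(A)$ then depends only on the Morita class of $\mathrm{Sg}(A)$.

### Method

In §2 we show that an action by relative braces yields a strict zigzag to the Hochschild complex with its usual braces. The construction is modelled on Keller's use of triangular matrix categories [K03].

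In §3 we show that Wang's braces come from conjugation in an algebra of operators on tensor words. The formula is analogous to the one for endomorphisms of Cuntz algebras [Cu]. The same conjugation acts on a version of the singular Yoneda category of Chen and Wang [CW], which is a model of $\mathrm{Sg}(A)$.

Sections 4 and 5 identify the source, the target and the induced map on cohomology. Section 6 proves Theorem C.

## 2. From actions to morphisms

In this section $k$ is any commutative ring. Gradings are cohomological, the suspension $s$ has degree $-1$, and $\tau=s^{-1}$. The sign $\pm$ is always the Koszul sign of the permutation of the symbols involved. A complex of $k$-modules is *cofibrant* if it is K-projective with projective terms.

### Braces

Let $T(V)$ be the tensor coalgebra of a graded module $V$. It has deconcatenation $w\mapsto\sum w_{(1)}\otimes w_{(2)}$, counit $\varepsilon$, and projection $\mathrm{pr}:T(V)\to V$.

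Suppose we are given a degree zero map $V\otimes T(V)\to V$, written $x\otimes w\mapsto x\{w\}$, with $x\{\,\}=x$ on the empty word. Put
$$x_1\cdots x_n*w=\sum\pm\, w_{(1)}\ x_1\{w_{(2)}\}\ w_{(3)}\cdots x_n\{w_{(2n)}\}\ w_{(2n+1)}.\tag{1}$$
This is the coalgebra morphism $T(V)\otimes T(V)\to T(V)$ determined by
$$\mathrm{pr}(v*w)=\varepsilon(v)\,\mathrm{pr}(w)+\mathrm{pr}(v)\{w\}.\tag{2}$$
We call $V$ a *brace module* if $x\{v\}\{w\}=x\{v*w\}$ for all $x,v,w$. Then $*$ is associative.

A *Br-algebra* structure on $s^{-1}V$ is a brace module structure together with a differential $\partial$ that makes $T(V)$ a dg bialgebra. We pass freely between $V$ and $s^{-1}V$. A morphism is *strict* if it is a linear map preserving the braces and the components of $\partial$.

A *multiplication* on a brace module is an element $m\in V^1$ with $m\{m\}=0$. It is primitive and satisfies $m*m=0$. Hence $\partial w=m*w-(-1)^{|w|}w*m$ defines a Br-algebra [GV]. The components of $\partial$ are
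$$\partial x=m\{x\}-(-1)^{|x|}x\{m\}\qquad\text{and}\qquad x_1\cdots x_n\mapsto m\{x_1\cdots x_n\}\quad(n\ge2).$$

For a small dg category $\mathcal Q$, put
$$T(s\mathcal Q)=\bigoplus s\mathcal Q(X_1,X_0)\otimes\dots\otimes s\mathcal Q(X_n,X_{n-1}).$$
The module $sC(\mathcal Q)=\operatorname{Hom}(T(s\mathcal Q),s\mathcal Q)$ of maps respecting sources and targets is a brace module under insertion of cochains. Its multiplication is $m_{\mathcal Q}=m_1+m_2$, where
$$m_1(sa)=-s\,da,\qquad m_2(sa\otimes sb)=(-1)^{|a|}s(ab).$$
This gives the usual $B_\infty$-structure on $C(\mathcal Q)$.

### Gluing

**Proposition 2.1.** *Let $(V',m')$ and $(V,m)$ be brace modules with multiplication. Let $R$ be a graded associative algebra with commuting right actions of $(T(V'),*)$ and $(T(V),*)$. Assume that, for $h\in T(V')$ and $g\in T(V)$,*
$$(\xi\eta)\cdot h=\sum\pm(\xi\cdot h_{(1)})(\eta\cdot h_{(2)}),\qquad(\xi\eta)\cdot g=\sum\pm(\xi\cdot g_{(2)})(\eta\cdot g_{(1)}).\tag{3}$$
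*Let $\delta\in R^1$ satisfy $\delta\cdot m'+\delta^2+\delta\cdot m=0$.*

*Then $E=V'\oplus R\oplus V$ is a brace module with multiplication $m'+\delta+m$, and the projections to $V'$ and $V$ are strict morphisms. The differential of $E$ is*
$$\partial(c,\xi,x)=(\partial c,\ \delta\cdot c+d\xi+\delta\cdot x,\ \partial x),\qquad d\xi=\delta\xi-(-1)^{|\xi|}(\xi\cdot m'+\xi\delta+\xi\cdot m).\tag{4}$$

*Proof.* Consider words each of whose letters lies in one of the three summands. For $c\in V'$, let $c\{w\}$ be the given brace if all letters of $w$ lie in $V'$, and zero otherwise. Do the same for $V$.

Call a word *ordered* if it has the form $hg$ or $h\eta g$, where $h$ is a word in $V'$, $\eta\in R$, and $g$ is a word in $V$. For $\xi\in R$ put
$$\xi\{hg\}=\xi\cdot h\cdot g,\qquad\xi\{h\eta g\}=\pm(\xi\cdot h\cdot g)\,\eta,$$
and put $\xi\{w\}=0$ if $w$ is not ordered.

The projections preserve braces, and hence $*$. This gives the brace identity for elements of $V'$ and of $V$. It remains to prove $\xi\{v\}\{w\}=\xi\{v*w\}$ for $\xi\in R$.

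In (1), the letter $x_i\{\dots\}$ lies in the same summand as $x_i$. So if a nonzero term of $v*w$ is ordered, then $v$ is ordered. In that case $w$ is ordered too: a letter of $V'$ absorbs only letters of $V'$, a letter of $V$ only letters of $V$, and a letter of $R$ only ordered words. Thus both sides vanish unless $v$ and $w$ are ordered. There remain four cases:

| $v$ | $w$ | ordered part of $v*w$ |
|---|---|---|
| $hg$ | $h'g'$ | $\pm(h*h')(g*g')$ |
| $hg$ | $h'\eta'g'$ | $\pm(h*h')\,\eta'\,(g*g')$ |
| $h\eta g$ | $h'g'$ | $\sum\pm(h*h'_{(1)})\ \eta\{h'_{(2)}g'_{(1)}\}\ (g*g'_{(2)})$ |
| $h\eta g$ | $h'\eta'g'$ | $\sum\pm(h*h'_{(1)})\ \eta\{h'_{(2)}\eta'g'_{(1)}\}\ (g*g'_{(2)})$ |

In the first two cases the identity holds because we have two commuting actions. In the third case, (3) gives
$$\xi\{v*w\}=\sum\pm\big((\xi\cdot h\cdot g)\cdot h'_{(1)}\cdot g'_{(2)}\big)\big(\eta\cdot h'_{(2)}\cdot g'_{(1)}\big)=\pm\big((\xi\cdot h\cdot g)\eta\big)\cdot h'\cdot g'=\xi\{v\}\{w\}.$$
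The fourth case is the third multiplied on the right by $\eta'$.

Finally,
$$(m'+\delta+m)\{m'+\delta+m\}=m'\{m'\}+(\delta\cdot m'+\delta^2+\delta\cdot m)+m\{m\}=0.$$
Formula (4) follows from the definition of the braces. ∎

### Actions on categories

**Definition 2.2.** An *action* of $(V,m)$ on a graded category $\mathcal S$ consists of:

- right $(T(V),*)$-module structures on all $\mathcal S(X,Y)$ such that composition satisfies the second rule in (3);
- elements $\mu_X\in\mathcal S(X,X)^1$ with $\mu_X^2+\mu_X\cdot m=0$.

The map $\xi\mapsto-(-1)^{|\xi|}\xi\cdot m$ is then a square-zero derivation, and the $\mu_X$ are Maurer–Cartan elements for it. So $\mathcal S$ becomes a dg category with differential
$$d_{\mathcal S}\,\xi=\mu_Y\xi-(-1)^{|\xi|}(\xi\mu_X+\xi\cdot m).\tag{5}$$

Up to reversing the composition, the operations $\xi\cdot w$ and $\mu_X\cdot w$ are the relative braces $\Gamma_{1,n}$ and $G_n$ of [HLQ, §3], with several objects. The element $\mu$ plays the role of the open part of their twisting element.

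**Theorem 2.3.** *Let $(V,m)$ act on $\mathcal S$. Let $\mathcal Q$ be a small dg category whose morphism complexes are cofibrant over $k$. Let $F:\mathcal Q\to\mathcal S$ be a dg functor inducing quasi-isomorphisms on morphism complexes. Then there are strict morphisms of Br-algebras*
$$V\xleftarrow{\ \sim\ }E\longrightarrow sC(\mathcal Q).$$
*The class of a cocycle $x\in V$ is sent to the class of a cocycle $c$ satisfying*
$$[F\tau c]=-[(\mu+F\tau)\cdot x]\quad\text{in }HH^*(\mathcal Q,\mathcal S).\tag{6}$$

*Proof.* Let $R=C(\mathcal Q,\mathcal S)=\operatorname{Hom}(T(s\mathcal Q),\mathcal S)$, with the convolution product, and let $V'=sC(\mathcal Q)$.

Insertion of cochains into the arguments is a right action of $T(V')$ on $R$, and it satisfies the first rule in (3). The action on values,
$$(\xi\cdot g)(v)=(-1)^{|g||v|}\xi(v)\cdot g,$$
is a right action of $T(V)$ satisfying the second rule. The two actions commute, since one is precomposition and the other is postcomposition.

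Let $\delta=\mu+F\tau$. Its component of arity $0$ is $X\mapsto\mu_{FX}$, and its component of arity $1$ is $sa\mapsto Fa$. The element $\delta\cdot m_{\mathcal Q}+\delta^2+\delta\cdot m$ has components only in arities $0,1,2$. They are
$$\mu_{FX}^2+\mu_{FX}\cdot m,\qquad d_{\mathcal S}Fa-F\,da,\qquad(-1)^{|a|}\big(F(ab)-Fa\,Fb\big),$$
and all three vanish. So Proposition 2.1 gives a Br-algebra $E$.

By (5), the differential $d$ on $R$ in (4) is
$$d\xi=d_{\mathcal S}\circ\xi-(-1)^{|\xi|}\xi\cdot m_{\mathcal Q}+[F\tau,\xi].$$
This is the Hochschild differential. Also $\delta\cdot c=F\tau c$ for $c\in V'$.

Hence the kernel of the surjection $E\to V$ is the cone of $F_*:C(\mathcal Q,\mathcal Q)\to C(\mathcal Q,\mathcal S)$. This cone is acyclic, because the bar resolution of $\mathcal Q$ is a cofibrant bimodule and $F$ is a quasi-isomorphism of bimodules. Formula (6) is the middle component of (4) for a cocycle $(c,\xi,x)$. ∎

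## 3. Singular braces as conjugation

From now on $A$ is a dg $k$-algebra such that $k\to A$ is injective with cofibrant cokernel $\bar A$. Over a field this only says that $A\neq0$.

It is also no restriction in Theorem A. There, $I=\{\varphi(1):\varphi\in\operatorname{Hom}_k(A,k)\}$ is the trace ideal of the projective module $A$, and a dual basis shows that it is finitely generated. Since $I=I^2$, we have $I=ke$ for an idempotent $e$, which acts as the identity on $A$. Replacing $k$ by $ke$ makes the unit split.

Put $W=sA$ and write $W^n$ for $W^{\otimes n}$.

### Operators on words

For graded modules $X$ and $Y$, put
$$\mathcal O_p(X,Y)=\prod_{n\ge0}\operatorname{Hom}(X\otimes W^n,\,Y\otimes W^p),\qquad\mathcal O(X,Y)=\operatorname{colim}_p\mathcal O_p(X,Y).$$
The transition maps are the injections $\xi\mapsto\xi\otimes1_W$, which we call *stabilization*. A map $X\otimes W^n\to Y\otimes W^p$ has *type* $(n,p)$ and *weight* $n-p$. Thus an element of $\mathcal O(X,Y)$ is a series of terms of increasing weight, all of which can be written with the same $p$.

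Maps are composed after stabilizing them until their types match. This makes $\mathcal O$ a graded category. The composite of maps of types $(n,p)$ and $(n',p')$ can be written with type $(n+n',p+p')$, so composition is defined on series.

Let
$$L=\mathcal O(k,k)=\bigcup_{p\ge 0}L_p,\qquad L_p=\operatorname{Hom}(T(W),W\otimes W^p).$$
This algebra has the endomorphism $\sigma(z)=1_W\otimes z$. It maps to each $\mathcal O(X,X)$ by $z\mapsto1_X\otimes z$, and we omit this map from the notation. We write $z^{(i)}=\sigma^{i-1}(z)$.

If $\xi$ has type $(n,p)$, then
$$\xi\,\sigma^n(z)=(-1)^{|\xi||z|}\sigma^p(z)\,\xi\qquad(z\in L),\tag{7}$$
since both sides equal $\xi\otimes z$.

### Conjugation

Compose linear maps from $T(L)$ to morphism spaces of $\mathcal O$ by the reversed convolution
$$(\varphi\psi)(w)=\sum\pm\,\varphi(w_{(2)})\,\psi(w_{(1)}).$$
Identify a morphism $\xi$ with the map $w\mapsto\varepsilon(w)\xi$, and let $\sigma$ act on values. The map $u=\varepsilon+\mathrm{pr}:T(L)\to L$ is invertible, by the geometric series. Put $U_0=1$ and
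$$U_n=\sigma^{n-1}(u)\cdots\sigma(u)\,u,\qquad\text{so that}\qquad U_{n+1}=\sigma^n(u)\,U_n=\sigma(U_n)\,u.$$

For $\xi$ of type $(n,p)$ define
$$\alpha(\xi)=U_p^{-1}\,\xi\,U_n,\qquad\xi\cdot w=\alpha(\xi)(w).\tag{8}$$
By (7) we have $\xi\sigma^n(u)=\sigma^p(u)\xi$. Hence $\alpha(\xi)$ does not change when $\xi$ is stabilized.

The definition extends termwise to series. Indeed, let $y$ have type $(a,q)$, and let $i\le n$ and $l\le p$. Then both $\xi y^{(i)}$ and $y^{(l)}\xi$ can be written with type $(n+a,p+q)$. So for fixed $p$ and $w$, all terms of $\xi\cdot w$ lie in a single $\mathcal O_{p'}$ independent of $n$, and their weights tend to infinity with $n$. Identities between these operations may therefore be checked on elements of a single type.

For $x\in L$ define
$$x\{w\}=\big(u\,\alpha(x)\big)(w).\tag{9}$$

**Proposition 3.1.** *Formula (9) makes $L$ a brace module. Formula (8) defines right $(T(L),*)$-module structures on the $\mathcal O(X,Y)$, and they satisfy the second rule in (3).*

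*Proof.* After stabilizing, we may assume that $\eta$ has type $(n,p)$ and $\xi$ has type $(p,q)$. Then
$$\alpha(\xi)\alpha(\eta)=U_q^{-1}\xi\,U_pU_p^{-1}\eta\,U_n=\alpha(\xi\eta).$$
This is the second rule in (3).

If $z\in L$ has type $(n,p)$, then $\sigma z$ has type $(n+1,p+1)$. Since $U_{n+1}=\sigma(U_n)u$, we get
$$\alpha(\sigma z)=u^{-1}\,\sigma(\alpha z)\,u.\tag{10}$$

Define $*$ by (1), using the operations (9). It is a coalgebra morphism, whether or not it is associative. To a map $\varphi$ on $T(L)$ associate three maps on $T(L)\otimes T(L)$:
$$\varphi''(v\otimes w)=\varepsilon(v)\varphi(w),\qquad\varphi^\alpha(v\otimes w)=\varphi(v)\cdot w,\qquad\varphi^*(v\otimes w)=\varphi(v*w).$$
Use reversed convolution in both variables. All three constructions are multiplicative; for the second this is the multiplicativity of $\alpha$. The first and third commute with $\sigma$. For the second, (10) gives
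$$(\sigma\varphi)^\alpha=(u'')^{-1}\sigma(\varphi^\alpha)\,u''.$$

For $L$-valued $\varphi$, definition (9) says that $(u''\varphi^\alpha)(v\otimes w)=\varphi(v)\{w\}$. Since $\alpha(1)=1$, equation (2) now reads
$$u^*=u''u^\alpha.$$
By induction, $U_n^*=U_n''U_n^\alpha$ for all $n$:
$$U_{n+1}''U_{n+1}^\alpha=\sigma(U_n'')\,u''\,(u'')^{-1}\sigma(U_n^\alpha)\,u''\,u^\alpha=\sigma(U_n^*)\,u^*=U_{n+1}^*.$$
Hence, for $\xi$ of type $(n,p)$,
$$\alpha(\xi)^\alpha=(U_p^\alpha)^{-1}(U_p'')^{-1}\,\xi\,U_n''\,U_n^\alpha=(U_p^*)^{-1}\,\xi\,U_n^*=\alpha(\xi)^*.$$
This says that $(\xi\cdot v)\cdot w=\xi\cdot(v*w)$. Finally, for $x\in L$,
$$u''\big(u\,\alpha(x)\big)^\alpha=u''u^\alpha\,\alpha(x)^\alpha=\big(u\,\alpha(x)\big)^*.$$
This says that $x\{v\}\{w\}=x\{v*w\}$. ∎

Let $x$ have type $(n,p+1)$. Then $u\,\alpha(x)=\sigma(U_p)^{-1}x\,U_n$. Expanding the products and the geometric series gives
$$x\{y_1\cdots y_r\}=\sum_{j=0}^r(-1)^{r-j}\sum_{\substack{1\le i_1<\dots<i_j\le n\\ 1\le l_r\le\dots\le l_{j+1}\le p}}\pm\ y_r^{(1+l_r)}\cdots y_{j+1}^{(1+l_{j+1})}\ x\ y_j^{(i_j)}\cdots y_1^{(i_1)}.\tag{11}$$

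On $L_0=sC(A)$ these are the usual braces. So $m=m_A\in L_0$ is a multiplication on $L$, and $L$ is a Br-algebra. Its product is
$$m\{xy\}=(-1)^{|x||y|}\,m_2\,\sigma(y)\,x,\tag{12}$$
and its higher products vanish.

### The action on modules

For a right dg $A$-module $X$, define $\mu_X\in\mathcal O(X,X)^1$ by its two components
$$x\mapsto dx,\qquad x\otimes sa\mapsto-(-1)^{|x|}xa.$$
The components of the equation $\mu_X^2+\mu_X\cdot m=0$ on $X$, $X\otimes W$ and $X\otimes W^2$ are $d^2=0$, the Leibniz rule, and associativity.

Let $\mathcal S$ be the graded category whose objects are dg $A$-modules, with $\mathcal S(X,Y)=\mathcal O(X,Y)$. We have proved the following.

**Corollary 3.2.** *The pair $(L,m)$ acts on $\mathcal S$ in the sense of Definition 2.2.*

For $\xi$ of type $(n,p)$, the differential (5) becomes
$$d_{\mathcal S}\,\xi=\Big(\mu_Y+\sum_{l=1}^pm^{(l)}\Big)\xi-(-1)^{|\xi|}\,\xi\Big(\mu_X+\sum_{i=1}^nm^{(i)}\Big).\tag{13}$$
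So $\mathcal S_p(X,Y):=\mathcal O_p(X,Y)$ is a subcomplex. The $A$-linear maps, regarded as maps of type $(0,0)$, form a dg subcategory of $\mathcal S$ with their usual differential.

## 4. Comparison with Wang's complex

### Syzygies

Let $A^+=k\oplus A$ be $A$ with a new unit adjoined. Dg $A^+$-modules are the same as possibly nonunital dg $A$-modules. Since $A^+\cong k\times A$, every such module $Z$ has a unital direct summand $Z^\circ=Z\cdot1_A$. Morphisms from a unital module in the derived category see only this summand. For bimodules we put $Z^\circ=1_A\cdot Z\cdot1_A$.

For a dg $A^+$-module $Z$, let $\Omega Z=Z\otimes W$, with the tensor differential and the action
$$(z\otimes sa)b=z\otimes s(ab)-(-1)^{|a|}za\otimes sb.$$
This is the suspension of the kernel of $Z\otimes A^+\to Z$. The structure maps $\mu_{\Omega^pZ}$ are given by $\mu_Z+\sum_{l=1}^pm^{(l)}$.

Let $BZ=Z\otimes T(W)\otimes A^+$ be the bar resolution, with augmentation $\epsilon:BZ\to Z$. Dividing by its part of length zero gives an exact sequence of dg modules
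$$0\to Z\otimes A^+\to BZ\xrightarrow{\ t\ }B\Omega Z\to0.\tag{14}$$
So $t$ defines a morphism $Z\to\Omega Z$ in the derived category, with fibre $Z\otimes A^+$. It is zero in $\mathbf D(k)$, because $Z\otimes A^+\to Z$ splits as a map of complexes. If $Z$ is a bimodule, then (14) is a sequence of bimodules. We write $t_p:Z\to\Omega^pZ$ for the iterated morphism.

For $x\in L_p$, let $f=\tau x\in\operatorname{Hom}(T(W),\Omega^pA)$. For a dg $A$-module $X$, let $\rho_X(f)\in\mathcal S_p(X,X)$ be $1_X\otimes f$ followed by the action $X\otimes A\to X$. By (8),
$$\rho_X(f)=-\mu_X\cdot x.\tag{15}$$

**Lemma 4.1.** *There are identifications of complexes*
$$\mathcal S_p(X,Y)=\operatorname{Hom}_{A^+}(BX,\Omega^pY),\qquad s^{-1}L_p=\operatorname{Hom}_{A\text{-}A^+}(BA,\Omega^pA)=C(A,\Omega^pA).$$
*In both cases, stabilization corresponds to composition with $t$ in the derived category.*

*Proof.* The first identification is formula (13).

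For the second, note that $\rho_A$ identifies $\operatorname{Hom}(T(W),\Omega^pA)$ with the left $A$-linear maps in $\operatorname{Hom}_{A^+}(BA,\Omega^pA)$. Letting $x$ act on the equation $\mu^2+\mu\cdot m=0$ gives
$$d_{\mathcal S}(\mu\cdot x)=-\mu\cdot\partial x.$$
By (15), the identification is therefore compatible with the differentials.

A closed map $\varphi:BX\to Z$ has the standard closed lift
$$\tilde\varphi:BX\to BZ,\qquad\tilde\varphi(x\otimes w\otimes a)=\sum\varphi(x\otimes w_{(1)}\otimes1)\otimes w_{(2)}\otimes a.$$
It is left linear if $\varphi$ is. We have $\epsilon\tilde\varphi=\varphi$, and $\epsilon t\tilde\varphi$ is the stabilization of $\varphi$. ∎

Let $\mathcal J\subset\mathbf D(A^e)$ be the triangulated subcategory generated by the bimodules $A\otimes U\otimes A$, where $U$ is a cofibrant complex.

**Lemma 4.2.** *Let $Z_0\to Z_1\to\cdots$ be morphisms in $\mathbf D(A^e)$ that vanish in $\mathbf D(k)$ and have cones in $\mathcal J$. Then, for every $X$, the natural map*
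$$\operatorname{colim}_p\operatorname{Hom}(X,Z_p)\longrightarrow\operatorname{Hom}_{\mathbf D(A^e)/\mathcal J}(X,Z_0)$$
*is bijective.*

*Proof.* The left side is a cohomological functor of $X$. It vanishes on each $A\otimes U\otimes A$ by adjunction, and hence on $\mathcal J$.

A morphism $X\to Z_p$ that is zero in the quotient factors through an object of $\mathcal J$. So it is zero in the colimit. This proves injectivity.

A morphism in the quotient is a fraction $X\leftarrow X'\to Z_0$, where the fibre $J$ of $X'\to X$ lies in $\mathcal J$. For large $p$ the composite $J\to X'\to Z_p$ vanishes. Then $X'\to Z_p$ extends to $X$. This proves surjectivity. ∎

### Normalization

Put $\bar W=s\bar A$. Wang's bimodule $\bar\Omega^pA=A\otimes\bar W^p$ is a quotient of $\Omega^pA$; let $\pi$ be the projection. Thus
$$sC_{sg}(A)=\operatorname{colim}_p\operatorname{Hom}(T(\bar W),W\otimes\bar W^p),$$
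with the Hochschild differential.

Wang's cup product is given by (12). His braces are given by (11), with the first output of each $y_i$ projected to $\bar W$. In [W, §5] and [CLW, §8] the composites in (11) are drawn as cacti; [CLW] writes out the mirror image of the sum (11).

**Proposition 4.3.** *There are strict quasi-isomorphisms of Br-algebras*
$$sC_{sg}(A)\xleftarrow{\ \sim\ }N\xrightarrow{\ \sim\ }L.$$
*The resulting isomorphism $H^*L\to H^*sC_{sg}(A)$ is induced by $\pi$.*

*Proof.* Let $N_p\subset L_p$ be the inverse image of the normalized cochains under the surjective chain map
$$\pi_*:sC(A,\Omega^pA)\to sC(A,\bar\Omega^pA).$$
It consists of the cochains that descend to maps $T(\bar W)\to W\otimes\bar W^p$. Stabilization preserves this condition. Put $N=\bigcup N_p$.

If the arguments in (11) lie in $N$, then every factor descends, and no $y_i$ acts on the first output of $x$. So $N$ is closed under braces, and these descend to Wang's braces. The same holds for the product (12). Thus $N$ is a Br-subalgebra of $L$, and $N\to sC_{sg}(A)$ is a strict morphism.

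The quotient $L_p/N_p$ is the quotient of $sC(A,\bar\Omega^pA)$ by the normalized cochains. It is acyclic because $\bar\Omega^pA$ is unital. Hence $N\to L$ is a quasi-isomorphism.

It remains to show that $\pi$ induces a bijection
$$\operatorname{colim}_p\operatorname{Hom}_{\mathbf D(A^e)}\big(A,\Sigma^n(\Omega^pA)^\circ\big)\longrightarrow\operatorname{colim}_p\operatorname{Hom}_{\mathbf D(A^e)}\big(A,\Sigma^n\bar\Omega^pA\big).$$
Sequence (14) and the last statement of Lemma 4.1 hold equally for the normalized bar resolution $Z\otimes T(\bar W)\otimes A$ of a unital module, compatibly with $\pi$. So $\pi$ is a map between two towers that both start at $A$. Their transition maps vanish in $\mathbf D(k)$ and have fibres $A\otimes W^p\otimes A$ and $A\otimes\bar W^p\otimes A$ respectively. By Lemma 4.2, both colimits map bijectively, and compatibly, to $\operatorname{Hom}_{\mathbf D(A^e)/\mathcal J}(A,\Sigma^nA)$. ∎

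## 5. Proof of Theorems A and B

Let $\mathcal T\supset\operatorname{per}A$ be an essentially small full triangulated subcategory of $\mathbf D(A)$ with the following property.

$(*)$ For $X,Y\in\mathcal T$ and $p\ge0$, every morphism $X\to(Y\otimes A^{\otimes p})\otimes A$ in $\mathbf D(A)$ factors through a perfect module.

Here $A$ acts on the last factor. The property holds in the three situations of Theorems A and B.

- **$\mathcal T=\mathbf D^{pc}(A)$, as in Theorem A.** The complex $Y\otimes A^{\otimes p}$ has bounded cohomology, and $k$ has finite global dimension. So the target is isomorphic to a bounded complex of projective $A$-modules, which we may take to be free. The terms of $X$ are finitely generated, so a chain map from $X$ lands in a subcomplex with finitely generated free terms.
- **$\mathcal T$ as in Theorem B(1).** The target is itself perfect.
- **$\mathcal T=\mathbf D^b(\operatorname{coh}\mathfrak X)$, as in Theorem B(2).** The target is a finite sum of shifts of direct sums of copies of the perfect generator. A morphism from a bounded coherent complex to such a uniformly bounded sum factors through a finite subsum.

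Let $\mathcal M_0$ be a small full dg category of cofibrant dg $A$-modules that contains $A$ and has homotopy category equivalent to $\mathcal T$. Let $\mathcal M\to\mathcal M_0$ be a semifree resolution that is the identity on objects. Over a field we may simply take $\mathcal M=\mathcal M_0$.

Let $q:\mathcal M\to\mathcal Q$ be the Drinfeld quotient, obtained by freely adjoining a contraction of each perfect object. Its morphism complexes are cofibrant over $k$. In the setting of Theorem A, $\mathcal Q$ is $\mathrm{Sg}(A)$. We use two standard facts.

- $H^0\mathcal Q$ is the Verdier quotient $\mathcal T/\operatorname{per}A$ [Dr, Theorem 3.4].
- Derived induction of bimodules $q^*:\mathbf D(\mathcal M^e)\to\mathbf D(\mathcal Q^e)$ sends the diagonal bimodule $\mathcal M$ to $\mathcal Q$ [K11, Proposition 3.10(a)]. By adjunction, restriction $HH^*(\mathcal Q)\to HH^*(\mathcal M,\mathcal Q)$ is bijective.

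### The model of the singularity category

For rings, and with normalized forms, the next result is due to Chen and Wang [CW]. We prove the version we need.

**Proposition 5.1.** *The dg functor $\mathcal M\to\mathcal M_0\subset\mathcal S$ extends to a dg functor $F:\mathcal Q\to\mathcal S$ that induces quasi-isomorphisms on morphism complexes.*

*Proof.* Fix $Y\in\mathcal M$. Put $Y_p=(\Omega^pY)^\circ$ and
$$G(X)=\operatorname{colim}_p\operatorname{Hom}_{\mathbf D(A)}(X,Y_p).$$
By Lemma 4.1, $G(X)=H^0\mathcal S(X,Y)$, naturally in $X\in H^0\mathcal M$.

The functor $G$ is cohomological. It vanishes on the shifts of $A$, because $t$ is zero on cohomology. So it vanishes on $\operatorname{per}A$. Taking $X=Y$ shows that perfect objects are contractible in $\mathcal S$. A choice of contractions defines $F$.

Let $\mathcal K$ be the class of modules $K$ such that every morphism from an object of $\mathcal T$ to $K$ factors through a perfect module. It is closed under shifts. We claim that it is closed under extensions.

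Let $K'\to K\to K''$ be a triangle with $K',K''\in\mathcal K$, and let $g:X\to K$ with $X\in\mathcal T$. The composite $X\to K''$ factors through a perfect $P''$. Let $X'\in\mathcal T$ be the fibre of $X\to P''$. The composite $X'\to K$ lifts to $K'$, so it factors through a perfect $P'$. Then $g$ factors through the homotopy pushout of $X\leftarrow X'\to P'$. This pushout is an extension of $P''$ by $P'$, so it is perfect. This proves the claim.

By (14) and $(*)$, the fibre $K_p$ of $t_p:Y\to Y_p$ therefore lies in $\mathcal K$.

Now consider the map $\operatorname{Hom}_{\mathcal T/\operatorname{per}A}(X,Y)\to G(X)$ induced by $F$.

*Injectivity.* Suppose a fraction $X\leftarrow X'\to Y$ is sent to zero. Then $X'\to Y_p$ vanishes for some $p$. So $X'\to Y$ factors through $K_p$, and hence through a perfect module. The fraction is zero.

*Surjectivity.* Let $g:X\to Y_p$. The composite $X\to\Sigma K_p$ factors through a perfect $P$. Let $X'$ be the fibre of $X\to P$. The composite $X'\to Y_p$ lifts to $Y$, and the fraction $X\leftarrow X'\to Y$ is sent to $g$.

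So $F$ is bijective on $H^0$ of morphism complexes. Since $\mathcal T$ is closed under shifts, the same holds in all degrees. ∎

Theorem 2.3, Corollary 3.2 and Propositions 4.3 and 5.1 now give strict morphisms of Br-algebras
$$sC_{sg}(A)\xleftarrow{\ \sim\ }N\xrightarrow{\ \sim\ }L\xleftarrow{\ \sim\ }E\longrightarrow sC(\mathcal Q).$$
This zigzag defines $\kappa$.

### The induced map on cohomology

Restriction to $\mathcal M$, followed by $F$, gives a bijection
$$r:HH^*(\mathcal Q)\xrightarrow{\ \sim\ }HH^*(\mathcal M,\mathcal S).$$

Let $x\in L_p$ be a cocycle, and put $f=\tau x$. For a morphism $a$ of $\mathcal M$, the map $Fa$ has type $(0,0)$, so $Fa\cdot x=0$ by (8). Restricting (6) to $\mathcal M$ and using (15), we obtain
$$r\big(\kappa[f]\big)=[\rho(f)].\tag{16}$$
Here $\rho(f)$ is the Hochschild cocycle of arity zero $X\mapsto\rho_X(f)\in\mathcal S_p(X,X)$.

We interpret $\rho$ through the functor used in [K18, §2], where it is called $H$:
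$$\Theta:\mathbf D(A^e)\to\mathbf D(\mathcal M^e),\qquad\Theta(Z)(X,Y)=\mathrm{RHom}_A(X,\,Y\otimes^{\mathbf L}_AZ).$$
This functor is induction in the variable $Y$ followed by coinduction in the variable $X$, both along the full inclusion of the object $A$ into $\mathcal M$. So it is fully faithful. It sends $A$ to the diagonal bimodule $\mathcal M$.

**Lemma 5.2.** *Put $Z_p=(\Omega^pA)^\circ$. The $\mathcal M$-bimodule $\mathcal S_p$ represents $\Theta(Z_p)$, and*
$$\rho:HH^*(A,Z_p)\longrightarrow HH^*(\mathcal M,\mathcal S_p)$$
*is the map induced by $\Theta$. In particular it is bijective.*

*Proof.* For an $A$-$A^+$-bimodule $Z$, put
$$h(Z)(X,Y)=\operatorname{Hom}_{A^+}(X\otimes_ABA,\ Y\otimes_AZ).$$
The modules $X\otimes_ABA=BX$ and $Y$ are cofibrant. So $h$ preserves quasi-isomorphisms, and $h(Z)$ represents $\Theta(Z^\circ)$. Since $Y\otimes_A\Omega^pA=\Omega^pY$, Lemma 4.1 gives $h(\Omega^pA)=\mathcal S_p$.

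The identification $\mathcal M\cong\Theta(A)$ is represented by the map $\mathcal M\to h(BA)$, $a\mapsto a\otimes1$. A Hochschild cocycle $f$ is a closed bimodule map $BA\to\Omega^pA$. So $\Theta(f)$ is represented by
$$\mathcal M(X,Y)\ni a\longmapsto(1_Y\otimes f)(a\otimes1)=\rho_Y(f)\circ a.$$
The Hochschild class of this bimodule map is that of $\rho(f)$. ∎

### Invertibility

Suppose that $\mathcal M$ is smooth, that is, its diagonal bimodule is compact. The bimodule $\mathcal S$ is the union of the $\mathcal S_p$, so
$$HH^*(\mathcal M,\mathcal S)=\operatorname{colim}_pHH^*(\mathcal M,\mathcal S_p).$$
By (16) and Lemma 5.2, $r\circ H^*(\kappa)$ is a colimit of bijections. Hence $E\to sC(\mathcal Q)$ is a quasi-isomorphism, and $\kappa$ is invertible in $\mathrm{Ho}(\mathrm{Br})$.

For a separated scheme of finite type over a perfect field, $\mathbf D^b_{dg}(\operatorname{coh}\mathfrak X)$ is smooth [Lu, Theorem 6.3]. This completes the proof of Theorem B. ∎

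### Comparison with Keller's map

Return to the setting of Theorem A. We recall the definition of $\Phi$ from [K18, §2].

The group $HH^n_{sg}(A)$ consists of the morphisms $A\to\Sigma^nA$ in the quotient of $\mathbf D^b(\operatorname{Mod}A^e)$ by the bounded complexes of projectives. Keller shows that $q^*\Theta$ kills these complexes. It sends $A$ to the diagonal bimodule $\mathcal Q$, and $\Phi$ is its effect on morphisms.

Under the standard identification of $H^*C_{sg}(A)$ with $HH^*_{sg}(A)$ [W, K18] and Proposition 4.3, a cocycle $f:A\to\Sigma^nZ_p$ represents the fraction $t_p^{-1}f$. Thus
$$\Phi[f]=(q^*\Theta t_p)^{-1}\circ q^*\Theta f.$$

Pass to adjoints, and use $F$ to identify the $\mathcal M$-bimodules $\mathcal Q$ and $\mathcal S$. We get
$$r\Phi[f]=v\circ\Theta f,$$
where $v:\Theta Z_p\to\mathcal S$ is adjoint to $(q^*\Theta t_p)^{-1}$. Since $q^*\Theta t_p$ is invertible, $v$ is the unique morphism in $\mathbf D(\mathcal M^e)$ for which $v\circ\Theta t_p$ is the canonical map $\mathcal M\to\mathcal S$.

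The inclusion $\mathcal S_p\subset\mathcal S$ has this property. Indeed, by Lemma 4.1, $t_p$ is represented by the $p$-fold stabilization of the cocycle $1_A$. The map $\rho_X$ sends this cocycle to the identity of $X\otimes W^p$, which is the identity of $X$ in $\mathcal S$.

So $v$ is the inclusion. By Lemma 5.2 and (16),
$$r\Phi[f]=[\rho(f)]=r\kappa[f].$$
Since $r$ is bijective, $H^*(\kappa)=\Phi$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem C

Reverse all tensor products and all words in §§3 and 4. This gives a brace module $L'$ with multiplication $m'$, stabilized by $z\mapsto1_W\otimes z$. It is connected to $sC^R_{sg}(A)$ by strict quasi-isomorphisms, and its conjugation actions satisfy the first rule in (3). It suffices to connect $L'$ with $L$.

Put
$$R_{p,q}=\prod_{l,n\ge0}\operatorname{Hom}(W^l\otimes A\otimes W^n,\ W^p\otimes A\otimes W^q),\qquad R=\operatorname{colim}_{p,q}R_{p,q},$$
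with stabilization on both sides. This is an algebra under composition. The algebra $L$ maps to $R$ by $z\mapsto1_A\otimes z$, and $L'$ maps to $R$ by $z'\mapsto z'\otimes1_A$. The two images commute in the graded sense.

Relation (7) holds in $R$, with types counted to the right of $A$. So formula (8) and the proof of Proposition 3.1 apply unchanged and give an action of $T(L)$ on $R$. Symmetrically, we get an action of $T(L')$. The two actions commute, because they are conjugations by elements of commuting subalgebras.

Let $\delta=\mu_A+\lambda$, where $\lambda(sa\otimes b)=ab$. The components of the equation $\delta\cdot m'+\delta^2+\delta\cdot m=0$ are as follows:

- on $A$, the equation $d^2=0$;
- on $W\otimes A$ and $A\otimes W$, the Leibniz rule;
- on $W^2\otimes A$, $W\otimes A\otimes W$ and $A\otimes W^2$, associativity.

So Proposition 2.1 gives strict morphisms
$$L'\longleftarrow L'\oplus R\oplus L\longrightarrow L.$$
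We show that both are quasi-isomorphisms. By (4) and symmetry, it suffices to show that $x\mapsto\delta\cdot x$ is a quasi-isomorphism $s^{-1}L\to R$.

Let $B^2A=A^+\otimes T(W)\otimes BA$ be the two-sided bar resolution. Let $A_{p,q}=W^p\otimes A\otimes W^q$ be the bimodule obtained from $A$ by applying $\Omega$ on the left $p$ times and on the right $q$ times. Expanding (4) as in (13) identifies $R_{p,q}$ with the complex of bimodule maps $B^2A\to A_{p,q}$. As in Lemma 4.1, the two stabilizations correspond to the left and right morphisms $t$. These commute, since both are given by passing to quotients of $B^2A$.

By (15), the map $x\mapsto\delta\cdot x$ sends $s^{-1}L_q$ to $R_{0,q}$. Up to sign it is composition with the left augmentation $B^2A\to BA$, which is a quasi-isomorphism of cofibrant bimodules. Put $R_{p,\infty}=\bigcup_qR_{p,q}$. We conclude that $s^{-1}L\to R_{0,\infty}$ is a quasi-isomorphism.

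It remains to show that $R_{0,\infty}\subset R$ is a quasi-isomorphism. The fibre of $A^\circ_{p,0}\to A^\circ_{p+1,0}$ is $A\otimes W^p\otimes A$, which lies in $\mathcal J$. By induction on $p$, the left module $A^\circ_{p,0}$ is built by finitely many cones from modules $A\otimes U$ with $U$ cofibrant. Hence the fibre $A^\circ_{p,0}\otimes W^q\otimes A$ of $A^\circ_{p,q}\to A^\circ_{p,q+1}$ also lies in $\mathcal J$. Lemma 4.2 gives
$$H^n(R_{p,\infty})=\operatorname{Hom}_{\mathbf D(A^e)/\mathcal J}(A,\Sigma^nA^\circ_{p,0}).$$
The morphisms $A^\circ_{p,0}\to A^\circ_{p+1,0}$ are invertible modulo $\mathcal J$. So every inclusion $R_{p,\infty}\subset R_{p+1,\infty}$ is a quasi-isomorphism, and therefore so is $R_{0,\infty}\subset R$. ∎
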